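\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent{\it Proof.}\ }{\hfill$\Box$\medskip}
\newcommand{\E}{\mathbf{E}}

\title{Subpolynomially Competitive Robot Navigation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the {\it navigation problem\/} a robot must walk to a target at distance
$n$ through a plane containing axis-parallel rectangular obstacles, which it
discovers only by touching them. We describe a randomized robot whose
expected path length, in every scene, is within a factor of
$2^{O(\sqrt{\log n})}$ of the shortest path. The target may be a line or a
point. The best factor previously known to us is $O(n^{4/9}\log n)$, from
1996, and deterministic robots cannot improve on $\Theta(\sqrt n)$. The
optimal randomized factor is therefore smaller than every positive power of
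$n$.

The robot is built recursively from a strategy for a simple game, in which
one of many candidates is reliable and candidates can only be compared in
pairs. A weaker strategy for the game adapts the marking algorithm for paging.
\end{abstract}

\section{Introduction}

A point robot stands in the plane among disjoint axis-parallel rectangles,
each of width and height at least one. It knows its own coordinates and
those of a target at distance $n$, but it has no map. It learns of an
obstacle by running into it, and it may slide along the sides of obstacles,
even where two of them touch. In the {\it wall problem\/} the target is a
vertical line. In the {\it point-to-point problem\/} it is a single point.
The cost is the distance walked.

A randomized robot is {\it $c$-competitive\/} if, in every scene,
\[
\E[\mbox{distance walked}] \;\le\; c\cdot d,
\]
where $d$ is the length of a shortest obstacle-avoiding path to the target.
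The scene is fixed before the robot makes its random choices. The
{\it competitive factor\/} $c$ is measured as a function of $n$.

Papadimitriou and Yannakakis \cite{py} introduced this problem and proved
that every deterministic robot has factor $\Omega(\sqrt n)$. Blum, Raghavan
and Schieber \cite{brs} matched this bound for both kinds of target, and
asked whether randomization helps in general. Berman {\em et al.}
\cite{bbfkrs} showed that it does, by achieving $O(n^{4/9}\log n)$. As far as
we know, their bound has not been improved. In the other direction, Karloff,
Rabani and Ravid \cite{krr} proved a lower bound of $\Omega(\log\log n)$, and
we know of no lower bound that grows faster than a power of $\log n$. It has
thus been open whether the randomized factor is polynomial in $n$.

We show that it is not. We give $2^{O(\sqrt{\log n})}$-competitive randomized
robots for the wall problem and for the point-to-point problem, with no
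further assumption on the scene. We do not determine the exact order of the
optimal factor, which may be polylogarithmic.

The closest earlier result concerns a special case. Blum {\em et al.}
\cite{brs} obtained the factor $2^{O(\sqrt{\log n\log\log n})}$ for the wall
problem when the robot has vision and all corners have integer
$x$-coordinates. They treat that case as a server problem on a line and solve
it by recursive marking. A server algorithm is shown every request. Our
robot, like that of \cite{bbfkrs}, must pay for everything it learns, and
this is the main difficulty.

\medskip

The weaker of our two strategies adapts the {\it marking algorithm\/} of Fiat {\em et al.}
\cite{fklmsy}. That algorithm chooses uniformly among the candidates not yet
marked. When $s$ candidates remain, an adversary who cannot see the choice
has only a $1/s$ chance of hitting it, and the total cost is a harmonic sum.

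For the robot, the candidates are about $b$ horizontal lanes, one of which
contains the shortest path for a while. The robot needs about $b$ good steps
forward. It cannot recognize a good step, since it does not know how far the
shortest path gets for a given cost. It can, however, try two lanes from the
same spot and see which one takes it farther. When the right lane performs
well, it can lose this comparison only to another good step. Marking the
losers at random turns this observation into a strategy that uses nearly
$O(b)$ trials in all, instead of $b$ trials for each step. A second strategy
brings the count to $O(b)$. Each level of the recursion then loses only a
constant factor.

The second strategy uses a known method for multi-armed bandits, due to Audibert
and Bubeck \cite{ab}. Learning from pairwise comparisons is known as the
dueling bandits problem \cite{ybkj}, and running ordinary bandit algorithms
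on the outcomes of duels appears in \cite{akj}. The passage from a wall to a
point follows \cite{brs}. What is new is the reduction of navigation to a
recursive sequence of such comparisons. We prove everything that we use.

\medskip

Section 2 fixes our terminology. Section 3 defines the comparison game and
solves it by marking, and Section 4 gives a faster solution. Section 5 treats
the wall problem and Section 6 the point-to-point problem. Section 7 lists
some open problems.

\section{Navigation problems}

Obstacles are open rectangles. A point or path is {\it free\/} if it meets
no obstacle. Since obstacles are disjoint, their boundaries are free. The
starting point and a point target are free. We call a vertical line a
{\it column\/} and a horizontal line a {\it row\/}, and we name each by its
coordinate. Our robots move only along rows and columns. They can always
{\it retrace\/} a path that they have walked. Throughout, $n\ge2$ and
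$\log$ is to base 2.

A {\it greedy path\/} is specified by two perpendicular directions. For
example, to go {\it up, sliding right\/}, the robot moves up whenever it can.
When an obstacle blocks it, it moves right as far as the corner of that
obstacle, and then continues up. A greedy path is monotone in both
coordinates, so its length is the sum of its horizontal and vertical
displacements.

For $u\ge1$, the {\it $u$-compressed scene\/} is obtained by dividing all
$y$-coordinates by $u$. Its obstacles still have width at least one, although
their heights may be small. A robot can carry out in the real scene any
procedure meant for the compressed scene, walking at most $u$ times as far.
Lemmas \ref{length}, \ref{progress} and \ref{room} below use only the bound
on widths, so they hold in compressed scenes.

\section{The marking algorithm for races}

A {\it race\/} is a game with $M$ {\it lanes\/}, played in {\it heats\/}.
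Before each heat, every lane is assigned a probability distribution of real
{\it scores\/}, and some set of scores is declared {\it good\/}. Any score
higher than a good score is also good. The distributions and the good set may
depend in any way on the earlier heats. The player names two lanes, a
{\it defender\/} and a {\it challenger\/}, which may coincide. Their scores
are drawn independently and shown to the player. The defender {\it loses\/}
if its score is at most that of the challenger. The heat is {\it good\/} if
at least one of the two scores is good.

The race ends at a time determined by the heats played so far, possibly
before the first heat. Two promises are made, the second in terms of a
parameter $\epsilon$ called the {\it error\/} of the race.
\begin{enumerate}
\item The race ends, at the latest, with the $M$th good heat.
\item There is a lane, the {\it favorite\/}, fixed in advance, whose score is
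good with probability at least $1-\epsilon$ in every heat of the race.
\end{enumerate}
The player is not told the distributions, the good sets, the favorite, or
whether the race has ended. The aim is to end the race in few heats.

Both of our strategies draw the defender and the challenger independently
from a single distribution on the lanes. Let $g_t$ be the probability that
heat $t$ is good, given the earlier heats. Conditionally on those heats we
have
\begin{align}
\Pr[\mbox{the defender loses}] &\ge 1/2, \label{half}\\
\Pr[\mbox{the defender loses}\mid\mbox{the defender is the favorite}]
 &\le g_t+\epsilon. \label{fav}
\end{align}
The first inequality holds because the two scores are independent and
identically distributed. The second holds because the favorite can lose only
if its own score is not good or the challenger's score is good. Moreover, if
$T$ is a stopping time no later than the end of the race, the first promise
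gives
\begin{equation}\label{few}
\E\sum_{t\le T}g_t\;\le\;M .
\end{equation}

The marking algorithm for races starts with all lanes unmarked, and gives up
if all of them become marked. When $s$ lanes are unmarked it plays a heat as
follows.
\begin{description}
\item[Choosing:] Draw the defender and the challenger independently and
uniformly from the unmarked lanes.
\item[Marking:] If the defender loses, mark it with probability $s/(6M)$.
\end{description}
Write $H_M=1+\frac12+\cdots+\frac1M$.

\begin{theorem}\label{marking}
If $\epsilon\le1/(12H_M)$, then with probability at least $1/2$ the marking
algorithm ends the race within $72MH_M$ heats.
\end{theorem}

\begin{proof}
Let $T$ be the number of heats played until the race ends or the algorithm
gives up. By (\ref{half}), a heat with $s$ unmarked lanes marks one of them
with probability at least $s/(12M)$. Hence
\[
\E T\le\sum_{s=1}^M\frac{12M}{s}=12MH_M,
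\]
and $T$ exceeds $72MH_M$ with probability at most $1/6$.

While the favorite is unmarked, it is the defender with probability $1/s$. By
(\ref{fav}), heat $t$ marks it with probability at most
\[
\frac1s\cdot(g_t+\epsilon)\cdot\frac{s}{6M}=\frac{g_t+\epsilon}{6M}.
\]
By (\ref{few}), the probability that it is marked during the first $T$ heats
is at most $(M+\epsilon\,\E T)/(6M)\le1/3$. The algorithm cannot give up
without marking the favorite. The two ways of failing thus have total
probability at most $1/2$.
\end{proof}

This theorem is already enough for a competitive factor of $n^{o(1)}$, as we
explain after Theorem \ref{wall}.

\section{Graded marks}

The factor $H_M$ comes from the slow final stages, when few lanes are left.
We can remove it by letting a mark lower the probability of a lane without
excluding it. The rule is the implicitly normalized forecaster of \cite{ab},
and the proof is the usual one for that rule, combined with
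(\ref{half})--(\ref{few}).

Each lane $i$ carries a total $L_i\ge0$ of marks, initially zero.
\begin{description}
\item[Choosing:] Let $p_i=64M/(L_i+\mu)^2$, where $\mu>-\min_iL_i$ is the
unique number for which $\sum_ip_i=1$. Draw the defender and the challenger
independently from $p$.
\item[Marking:] If the defender $i$ loses, add $1/p_i$ to $L_i$.
\end{description}

\begin{theorem}\label{graded}
If $\epsilon\le1/8$, then with probability at least $7/8$ graded marking ends
the race within $544M$ heats.
\end{theorem}

\begin{proof}
For a probability vector $q$ on the lanes let
\[
F(q,L)=\sum_i\left(q_iL_i-16\sqrt{Mq_i}\right),
\]
and let $\Phi(L)=\min_qF(q,L)$. Substituting $L_i=8\sqrt{M/p_i}-\mu$ gives
\[
F(q,L)-F(p,L)=\sum_i c_i\left(\sqrt{q_i}-\sqrt{p_i}\right)^2,
\qquad c_i=8\sqrt{M/p_i}.
\]
In particular $p$ attains the minimum, and $\Phi(0)=-16M$.

Suppose that defender $i$ loses, so that $L_i$ grows by $\gamma=1/p_i$. By
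the identity above, $\Phi$ grows by at least
\[
\min_{v\in\mathbb R}\left(\gamma v^2+c_i(v-\sqrt{p_i})^2\right)
=\frac{p_i\gamma c_i}{\gamma+c_i}
\ge1-\frac{\gamma}{c_i}
=1-\frac1{8\sqrt{Mp_i}} .
\]
If the defender does not lose, $\Phi$ is unchanged. By (\ref{half}) and the
Cauchy--Schwarz inequality, the expected growth of $\Phi$ in one heat is at
least
\[
\frac12-\sum_i\frac{\sqrt{p_i}}{8\sqrt M}\ge\frac38 .
\]
By (\ref{fav}), the expected growth of the favorite's total $L_*$ in heat $t$
is at most $g_t+1/8$.

Let $T$ be the number of heats in the race or $544M$, whichever is smaller.
Taking $q$ concentrated on the favorite shows that $\Phi(L)\le L_*$ at all
times. We take expectations after $T$ heats and use (\ref{few}):
\[
-16M+\frac38\,\E T\;\le\;M+\frac18\,\E T .
\]
Thus $\E T\le68M$, and $T=544M$ has probability at most $1/8$.
\end{proof}

\section{Reaching a wall}

The robot starts at the origin, and the wall is the column $a$, where
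$0<a\le n$. Fix an integer $b\ge2$, and put
\[
\delta_j=b^j,\qquad r_j=2b^{j+1},\qquad M=2b+1 .
\]
The basic procedure is a {\it run of level $j$ toward height $z$\/}. Its
purpose is to get as far as the shortest path gets at cost $\delta_j$,
provided that this path is within $r_j$ of height $z$. A run uses fresh
random bits and no information from other runs. For the analysis we let runs
continue past the wall. The real robot stops when it first touches the wall.

A run from the point $(x_0,y_0)$ consists of an approach, followed by a
crossing if $j=0$ and by a race if $j\ge1$.
\begin{description}
\item[Approaching:] Go vertically toward height $z$, sliding right, until
that height is reached. If column $x_0+\delta_j$ is reached first, end the
run there.
\item[Crossing ($j=0$):] Walk right, and end the run at column $x_0+1$. If an
obstacle blocks the way before that, search its left side, first upward and
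then downward, for a corner whose height is within $r_0+1$ of $z$. If there
is none, end the run. Otherwise walk right from that corner, along the
obstacle, to column $x_0+1$.
\item[Racing ($j\ge1$):] Play $544M$ heats of graded marking. The lanes are
the heights $z+2i\delta_j$ for $-b\le i\le b$. In a heat, make a run of level
$j-1$ toward the defender, retrace it, and make a run of level $j-1$ toward
the challenger. The score of a run is the column in which it ends. Finish the
heat at the endpoint of a run with the higher score, retracing the second run
and walking the first again if necessary.
\end{description}
The last walk in a crossing is possible because the obstacle has width at
least one. A run never ends to the left of its starting point, so the robot's
column never decreases from one heat to the next.

\begin{lemma}\label{length}
A run of level $j$ toward $z$ from $(x_0,y_0)$ has length at most
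$|y_0-z|+B_j$, where $B_j=C^{j+1}b^{j+2}$ and $C=2^{14}$. After its approach
has reached height $z$, it stays within $2r_j$ of that height.
\end{lemma}

\begin{proof}
The approach has length at most $|y_0-z|+\delta_j$. A run of level 0 moves
right by at most 1 in all. Its search has length at most $3(r_0+1)$ and stays
within $r_0+1\le2r_0$ of $z$. Since $1+3(r_0+1)=6b+4\le B_0$, the lemma holds
for $j=0$.

Let $j\ge1$, and suppose that a heat starts within $2r_j$ of height $z$. Each
lane $z'$ satisfies $|z'-z|\le r_j$. A run toward $z'$ moves monotonically
toward $z'$, and by induction it then stays within $2r_{j-1}\le r_j$ of $z'$.
So the whole heat stays within $2r_j$ of $z$, and the same follows for all
the heats.

Each of the two runs of a heat therefore starts within $3r_j$ of its lane,
and has length at most $3r_j+B_{j-1}$. The first is walked at most three
times and the second at most twice. There are $544M\le1360b$ heats. Hence the
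length of the run of level $j$ is at most $|y_0-z|$ plus
\[
b^j+6800b\left(6b^{j+1}+C^jb^{j+1}\right)\;\le\;C^{j+1}b^{j+2}.
\]
\end{proof}

To measure progress, suppose that there is a free polygonal path $\pi$ from
the origin to the wall whose total vertical movement is at most $n$. For
$0\le x<a$, consider the infimum of the times at which $\pi$ is strictly to
the right of column $x$. At that moment $\pi$ is on column $x$. Let $Y(x)$ be
its height, and let $V(x)$ be its total vertical movement so far. Define
\[
\tau(x)=x+V(x)\quad(0\le x<a),\qquad\tau(x)=\infty\quad(x\ge a).
\]
The robot knows neither $Y$ nor $\tau$. The function $\tau$ is nondecreasing,
its finite values lie in $[0,2n)$, and
\begin{equation}\label{lip}
(x'-x)+|Y(x')-Y(x)|\;\le\;\tau(x')-\tau(x)\qquad(0\le x\le x'<a).
\end{equation}
Also, the point $(x,Y(x))$ cannot lie on the left side of an obstacle,
strictly between its corners. Indeed $\pi$ has points strictly to the right
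of column $x$ and arbitrarily close to $(x,Y(x))$, and these would be inside
the obstacle.

\begin{lemma}\label{progress}
Suppose that a run of level $j$ toward $z$ starts in a column $x_0\in[0,a)$
with $|Y(x_0)-z|\le r_j$. With probability at least $7/8$ it ends in a column
$x_1$ with $\tau(x_1)\ge\tau(x_0)+\delta_j$.
\end{lemma}

\begin{proof}
By (\ref{lip}) and the definition of $\tau$, the conclusion holds whenever
$x_1\ge x_0+\delta_j$ or $x_1\ge a$. This covers a run that ends during its
approach.

Let $j=0$. The only remaining case is that the run ends in a column $x_1<a$
because it finds no corner. Then the blocking side contains, strictly between
its corners, all heights within $r_0+1$ of $z$. Hence $|Y(x_1)-z|>r_0+1$, so
$|Y(x_1)-Y(x_0)|>1$, and (\ref{lip}) gives the conclusion.

Let $j\ge1$. We check that the heats form a race with error $1/8$. Write $x$
for the robot's column before a heat. Declare that the race has ended as soon
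as $\tau(x)\ge\tau(x_0)+\delta_j$. In a heat before the end, call a score
$x'$ good if $\tau(x')\ge\tau(x)+\delta_{j-1}$. Any score higher than a good
one is good, because $\tau$ is nondecreasing. The two scores are independent
given the lanes, because the runs start from the same point and use fresh
random bits.

The robot finishes each heat in the column with the higher score. So no heat
decreases $\tau(x)$, and a good heat increases it by at least $\delta_{j-1}$.
The race therefore ends after at most $b\le M$ good heats. This is the first
promise.

The lanes are spaced $2\delta_j$ apart and extend from $z-r_j$ to $z+r_j$.
Hence some lane $z_*$ is within $\delta_j$ of $Y(x_0)$. Take it as the
favorite. Before the race ends we have $\tau(x)<\tau(x_0)+\delta_j$. Thus
$x<a$, and by (\ref{lip}),
\[
|Y(x)-z_*|\le|Y(x)-Y(x_0)|+|Y(x_0)-z_*|\le2\delta_j=r_{j-1}.
\]
By induction, a run of level $j-1$ toward $z_*$ has a good score with
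probability at least $7/8$. This is the second promise.

By Theorem \ref{graded}, the race ends within the $544M$ heats with
probability at least $7/8$. Any heats played after that cannot decrease the
robot's column.
\end{proof}

We can now give the wall algorithm. Take $b=2^{\lceil\sqrt{\log n}\,\rceil}$,
and let $J$ be the least integer with $b^J\ge2n$. For $u=1,2,4,\ldots$ the
robot makes an {\it attempt\/}, which is a run of level $J$ toward height 0
from the origin in the $u$-compressed scene. If the attempt does not reach
the wall, the robot retraces it and doubles $u$.

\begin{theorem}\label{wall}
If the wall is at distance at most $n$ and the shortest free path to it has
length $d$, the wall algorithm reaches it after walking an expected distance
of at most $2^{O(\sqrt{\log n})}\max(n,d)$. In particular it is
$2^{O(\sqrt{\log n})}$-competitive for the wall problem.
\end{theorem}

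\begin{proof}
We have $b^J<2nb$ and $J\le\sqrt{\log n}+2$. Therefore
\[
B_J\le2n\,b^3C^{J+1}=n\cdot2^{O(\sqrt{\log n})}.
\]
By Lemma \ref{length}, attempt $u$ and its retracing cost at most $2uB_J$ in
the real scene.

Let $u_*\ge1$ be the least power of two with $u_*n\ge d$, so that
$u_*n\le2\max(n,d)$. For $u\ge u_*$, a shortest path has vertical movement at
most $n$ in the $u$-compressed scene, and we may use it as $\pi$. Then
$|Y(0)|\le n\le r_J$. By Lemma \ref{progress}, with probability at least
$7/8$ the attempt ends in a column $x_1$ with $\tau(x_1)\ge\delta_J\ge2n$.
This means that $x_1\ge a$, so the robot has touched the wall.

The attempts are independent, so the expected distance is at most
\[
2B_J\Bigl(u_*+u_*\sum_{i\ge0}(2/8)^i\Bigr)\le5u_*B_J
\le\frac{10B_J}{n}\max(n,d).
\]
When the wall is at distance exactly $n$ we have $d\ge n$, which gives the
last statement.
\end{proof}

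The plain marking algorithm can be used in place of graded marking. Each
score is then the best of $\lceil\log(12H_M)\rceil$ independent runs, which
reduces an error of $1/2$ to the error required by Theorem \ref{marking}. The
constant $C$ becomes a power of $\log b$, and a suitable choice of $b$ gives
the factor $2^{O(\sqrt{\log n\log\log n})}$.

\section{Reaching a point}

Blum {\em et al.} \cite{brs} reach a point by combining a wall algorithm with
a deterministic algorithm for what they call the room problem. We follow
their plan. Bar-Eli {\em et al.} \cite{bbfy} found a better room algorithm,
but the recursive method of \cite{brs} is enough here. We prove the version
that we need, which must work in compressed scenes.

A {\it staircase\/} for a point $q=(q_x,q_y)$ is a free path, moving only up
and right, from $(q_x-w,q_y)$ to $(q_x,q_y+h)$ for some $w,h\ge0$. Its
{\it size\/} is $\max(w,h)$, and its {\it box\/} is the closed rectangle with
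these two endpoints as opposite corners. The point $q$ is the lower right
corner of the box. If $w=0$ or $h=0$, then $q$ is on the staircase.

\begin{lemma}\label{room}
Suppose that the robot stands on a known staircase for $q$ of size at most
$n$. By walking a distance of at most $n\cdot2^{O(\sqrt{\log n})}$, it can
reach $q$ if $q$ is free. Otherwise it can reach a point of the box on the
boundary of the obstacle containing $q$.
\end{lemma}

\begin{proof}
Fix an integer $m\ge2$ and let $S_j=m^j/2$. We give a procedure for
staircases of size at most $S_j$, and we write $W_j$ for the greatest
distance that it walks. Take $q$ as the origin.

For $j=0$ the robot goes to the lower end of the staircase and walks right.
An obstacle that blocks it before it reaches $q$ has width at least one, and
so contains $q$. Thus $W_0\le2$.

For $j\ge1$ the robot repeatedly replaces its staircase $\Gamma$ by a smaller
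one, until $w=0$ or $h=0$, when it walks to $q$. Let
\[
w'=\max(w-S_{j-1},0),\qquad h'=\max(h-S_{j-1},0),\qquad
K=[-w',0]\times[0,h'].
\]
Each repetition has two steps.

{\it The first step reaches $K$.} If $\Gamma$ meets $K$, the robot walks
there. Otherwise $\Gamma$ meets row $h'$ to the left of $q'=(-w',h')$ and
meets column $-w'$ above $q'$. The part of $\Gamma$ between these points is a
staircase for $q'$ of size at most $S_{j-1}$, and the robot applies the
procedure to it. If it reaches $q'$, it is in $K$.

Otherwise it is in the box of $\Gamma$, on the boundary of an obstacle
$(x_1,x_2)\times(y_1,y_2)$ containing $q'$. The two points of $\Gamma$ just
mentioned are free, so $x_1\ge-w$ and $y_2\le h$. Thus the upper left corner
of the obstacle is in the box. It follows that the part of its boundary
within the box is connected and has length at most $4S_j$. The robot explores
this part. If $x_2\le0$, it finds the point $(x_2,h')$ of $K$. If $y_1\ge0$,
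it finds the point $(-w',y_1)$ of $K$. In the remaining case the obstacle
contains $q$, and the procedure is finished.

{\it The second step builds a new staircase.} From its point in $K$ the robot
goes down, sliding right, until it meets row 0 or column 0. It is still in
$K$.

If it is on row 0, it goes up, sliding right, until it meets $\Gamma$ or
column 0. One of these happens within the box, because a path from the bottom
of the box to the top must meet $\Gamma$. If it meets $\Gamma$, it follows
$\Gamma$ to its upper end. It now knows a staircase for $q$ with dimensions
at most $w'$ and $h$. If instead it is on column 0, it goes left, sliding
down, and in the same way obtains a staircase with dimensions at most $w$ and
$h'$.

Each repetition lowers $\lceil w/S_{j-1}\rceil+\lceil h/S_{j-1}\rceil$, so
there are at most $2m$ of them. Each consists of at most one recursive call
and $O(S_j)$ further walking. Therefore $W_j\le2m(W_{j-1}+O(S_j))$, or
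\[
W_j/S_j\le2\,W_{j-1}/S_{j-1}+O(m).
\]
This gives $W_j=O(m2^jS_j)$. Take $m=2^{\lceil\sqrt{\log n}\,\rceil}$ and the
least $j$ with $S_j\ge n$. Then $S_j\le mn$ and $j\le\sqrt{\log n}+2$, and
the bound follows.
\end{proof}

\begin{theorem}\label{point}
There is a $2^{O(\sqrt{\log n})}$-competitive randomized robot for the
point-to-point problem.
\end{theorem}

\begin{proof}
Take the target as the origin, and let $d\ge n$ be the length of a shortest
free path to it. The robot first follows a greedy path whose two directions
both lead toward the target, until it is on the target's row or column. This
costs at most $2n$. The assumptions on the scene are unchanged by reflections
and by exchanging the axes. Unless the robot has already arrived, we may
therefore suppose that it is at $s=(-a,0)$ with $0<a\le n$. There is a free
path from $s$ to the target of length at most $d+2n\le3d$.

Next the robot applies the wall algorithm to column 0. Let $W$ be the
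distance walked in doing so. By Theorem \ref{wall},
$\E W\le2^{O(\sqrt{\log n})}d$. The robot arrives at a point $(0,y_0)$ with
$|y_0|\le W$, and by reflection we may suppose that $y_0\ge0$.

It now goes down, sliding left, until it meets row 0 or column $-a$. Call
this path $\Gamma$. If $\Gamma$ ends on row 0, then its reverse is a
staircase for the target. Otherwise $\Gamma$ joins the left and right sides
of the rectangle $[-a,0]\times[0,y_0]$. In that case the robot retraces its
steps to $s$ and goes up, sliding right, until it meets $\Gamma$ or column 0.
One of these happens within the rectangle. If it meets $\Gamma$, it follows
$\Gamma$ to $(0,y_0)$. In every case, after a further $O(n+W)$ walking, the
robot stands on a known staircase for the target with $w\le n$ and $h\le W$.

Finally, let $u=\max(1,h/n)$. In the $u$-compressed scene the staircase has
size at most $n$. The target is free, so by Lemma \ref{room} the robot
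reaches it after walking a real distance of at most
\[
un\cdot2^{O(\sqrt{\log n})}\le\max(n,W)\cdot2^{O(\sqrt{\log n})}.
\]
Adding the costs and taking expectations gives $2^{O(\sqrt{\log n})}d$.
\end{proof}

\section{Extensions}

The main remaining question is whether a polylogarithmic factor is possible.
Our bound balances a constant loss at each of about $\log n/\log b$ levels
against a single loss of a power of $b$. A better constant in Theorem
\ref{graded} would not change its form. For metrical task systems, where all
the costs are revealed, polylogarithmic factors are known \cite{bbbt}. A
superpolylogarithmic lower bound for navigation would show that paying for
information makes an essential difference.

The race strategies use no geometry, and they may be useful in other problems
where candidates can be compared but not evaluated. Our use of them does
depend on the obstacles being rectangles, because the robot must be able to
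change height without losing ground. We do not know how to do this among
arbitrary convex obstacles. In three dimensions the same recursion would have
about $b^2$ lanes for $b$ good heats, and so would lose a factor of about $b$
at each level. The best randomized factor in each of these settings is left
open.

\begin{thebibliography}{99}

\bibitem{akj} N. Ailon, Z. Karnin and T. Joachims. Reducing dueling bandits
to cardinal bandits. In {\em Proc. ICML}, 2014.

\bibitem{ab} J.-Y. Audibert and S. Bubeck. Minimax policies for adversarial
and stochastic bandits. In {\em Proc. COLT}, 2009.

\bibitem{bbfy} E. Bar-Eli, P. Berman, A. Fiat and P. Yan. Online navigation
in a room. {\em Journal of Algorithms}, 17:319--341, 1994.

\bibitem{bbbt} Y. Bartal, A. Blum, C. Burch and A. Tomkins. A
polylog($n$)-competitive algorithm for metrical task systems. In
{\em Proc. STOC}, 1997.

\bibitem{bbfkrs} P. Berman, A. Blum, A. Fiat, H. Karloff, A. Ros\'en and
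M. Saks. Randomized robot navigation algorithms. In {\em Proc. SODA}, 1996.

\bibitem{brs} A. Blum, P. Raghavan and B. Schieber. Navigating in unfamiliar
geometric terrain. {\em SIAM Journal on Computing}, 26:110--137, 1997.
Preliminary version in {\em Proc. STOC}, 1991.

\bibitem{fklmsy} A. Fiat, R. M. Karp, M. Luby, L. A. McGeoch, D. D. Sleator
and N. E. Young. Competitive paging algorithms. {\em Journal of Algorithms},
12:685--699, 1991.

\bibitem{krr} H. Karloff, Y. Rabani and Y. Ravid. Lower bounds for randomized
$k$-server and motion-planning algorithms. {\em SIAM Journal on Computing},
23:293--312, 1994.

\bibitem{py} C. H. Papadimitriou and M. Yannakakis. Shortest paths without a
map. {\em Theoretical Computer Science}, 84:127--150, 1991.

\bibitem{ybkj} Y. Yue, J. Broder, R. Kleinberg and T. Joachims. The
$K$-armed dueling bandits problem. {\em Journal of Computer and System
Sciences}, 78:1538--1556, 2012.

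\end{thebibliography}

\end{document}
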